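\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\ol}{\overline}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Bs}{{\rm Bs}}
\newcommand{\ms}{\mathscr}
\numberwithin{equation}{section}

\begin{document}
\title[Twistor spaces with a net of fundamental divisors]
{Classification of twistor spaces on $n\mathbb{CP}^2$ with a net of fundamental divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Moishezon twistor spaces on $n\CP^2$, $n\ge4$, whose half-anticanonical system is two-dimensional. These are the spaces of Campana and Kreussler. We show that their self-dual structures correspond bijectively to sets of $n$ distinct points in the quotient of hyperbolic 3-space by a point reflection, up to rotation. The twistor space is obtained from an explicit conic bundle modelled on the deformation of the $D_n$-singularity, just as a LeBrun twistor space is modelled on $A_{n-1}$. The main point is that every set of points occurs. In general there is no continuous symmetry from which to construct the twistor lines, and we obtain them by a continuity method, based on a maximum principle for scalar-flat K\"ahler metrics. As consequences, the moduli space is connected, and for $n\ge5$ all twistor spaces with at least a net of fundamental divisors are now explicitly listed.
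\end{abstract}
\maketitle

\section{Introduction}
LeBrun \cite{LB91} attached a self-dual conformal structure on $n\CP^2$ to any set of $n$ distinct points of the hyperbolic space $\ms H^3$. Its twistor space is a modification of a conic bundle over a quadric, with an equation
\begin{equation}\label{eq:A}
w_1w_2=\varphi_1\varphi_2\cdots\varphi_n ,
\end{equation}
where the $\varphi_i$ are the linear forms corresponding to the points. Let $F$ be the square root of the anticanonical bundle of a twistor space. Kreussler \cite[Theorems 3.6 and 3.7]{Kr99} showed that, for $n\ge5$, the LeBrun spaces are the only ones with $\dim|F|\ge3$, and that $\dim|F|=2$ holds exactly for the spaces investigated in \cite{Kr97,CK98}. These Campana--Kreussler spaces exist for all $n\ge4$. They are Moishezon, they contain no divisor of degree one, and they are birational to conic bundles over $\CP^2$. Their existence was proved by a small deformation.

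Honda \cite{Hon10} studied the generic Moishezon twistor spaces on $4\CP^2$, leaving aside those of Campana--Kreussler type. He presented them as double coverings, found the form of the branch divisor, and showed that they have nine moduli. In \cite{Hon23} he extended the description to Moishezon twistor spaces with $\dim|F|=1$ for all $n$. Such results lead from a twistor space to an equation. The converse problem is to decide which equations come from twistor spaces, and it requires one to foliate a given threefold by real rational curves. LeBrun solved it for \eqref{eq:A} by writing down the metrics with the help of a circle action.

In this paper we solve the problem in both directions for the Campana--Kreussler spaces, for every $n\ge4$. Regard $\ms H^3$ as the unit ball in $\mathbb R^3$, and take $n$ distinct points $\pm a_1,\dots,\pm a_n$ of $\ms H^3/\{\pm1\}$. Put $q=x_1^2+x_2^2+x_3^2$ and $\ell_i=a_i\cdot x$. We define a conic bundle $X_a$ over $\CP^2$ whose local equation is
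\begin{equation}\label{eq:D}
y_1^2-qy_2^2-2y_2\prod_{i=1}^n\ell_i
+\frac1q\Big\{\prod_{i=1}^n(\ell_i^2-q)-\prod_{i=1}^n\ell_i^2\Big\}=0 .
\end{equation}
We prove the following.
\begin{itemize}
\item[(i)] Every Campana--Kreussler space is obtained from some $X_a$ by a small resolution and the contraction of the divisor at infinity to a curve (Theorem \ref{thm:form}).
\item[(ii)] Every set of $n$ distinct points of $\ms H^3/\{\pm1\}$ arises in this way from a self-dual structure on $n\CP^2$. No genericity or smallness condition is needed (Theorem \ref{thm:exist}).
\item[(iii)] Two such structures are conformally equivalent if and only if the sets of points differ by a rotation (Theorem \ref{thm:moduli}).
\end{itemize}
Thus these structures form a connected family of dimension $3n-3$, compared with $3n-6$ for LeBrun's family, and a general member has no conformal automorphism other than the identity. For $n=4$ the dimension is nine, the same as for the spaces of \cite{Hon10}.

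In Section \ref{s:X} we construct $X_a$. In Section \ref{s:Z} we analyze the map given by $|F|$ and prove (i). Section \ref{s:exist} is the main part and proves (ii). The fibres of $X_a$ over $\RP^2$ provide the twistor lines over a neighborhood of an embedded $\RP^2$ in the 4-manifold. The complement of this $\RP^2$ is identified with a surface in $\mathbb C^3$, and it carries a scalar-flat K\"ahler metric. We show by the maximum principle that this metric is controlled everywhere once it is controlled near $\RP^2$. Hence the twistor structure cannot degenerate as the points move. In Section \ref{s:moduli} we prove (iii) and determine the conformal automorphism groups.

We add some words on earlier work. The conic bundle structure in Section \ref{ss:map} is due to Campana and Kreussler \cite{CK98}; we give proofs because we need it in a precise form. The equation \eqref{eq:D} has the shape familiar from gravitational instantons of type $D_n$ (see \cite{CH05}), which suggested our normal form. Continuity methods for K\"ahler metrics on surfaces go back to, among others, \cite{CLW08}. Our estimate combines the Chern--Lu inequality \cite{Lu68} with a computation of Chen and Cheng \cite{CC21}. We do not obtain a closed formula for the metrics, and our results do not address the twistor spaces with $\dim|F|\le1$.

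\vspace{3mm}\noindent
{\bf Notations and Conventions.}
Throughout, $n\ge4$. Real structures are denoted by $\sigma$, and $\ol D=\sigma(D)$. An object is called real if it is $\sigma$-invariant. The degree of a divisor on a twistor space is its intersection number with a twistor line, so that $F$ has degree two. A small resolution is a resolution which contracts no divisor; it is an isomorphism over the non-singular locus.

\section{A construction of conic bundles over the plane}\label{s:X}

Let $B=\{q=0\}\subset\CP^2$, let $Q=\{t^2=q\}\subset\CP^3$, and let $p:Q\to\CP^2$ be the double covering $(x,t)\mapsto x$. We also write $B$ for the curve $t=0$ on $Q$. Put
$$\iota(x,t)=(x,-t),\qquad \sigma(x,t)=(\ol x,-\ol t).$$
The involution $\iota$ exchanges the two rulings of $Q$, while $\sigma$ preserves them and has no fixed point. We fix one ruling $\rho:Q\to\CP^1$. The bundle $\ms O(j,k)$ has degree $k$ on the fibres of $\rho$ and degree $j$ on those of the other ruling. We put
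$$\ms L=\ms O(2n-3,3),\qquad V=p_*\big(\ms L\otimes p^*\ms O(-1)\big)=p_*\ms O(2n-4,2).$$

The norm $\Nm\xi=\xi\cdot\iota^*\xi$ is a quadratic map from $p_*\ms L$ to a line bundle of degree $2n$. We identify that bundle with $\ms O(2n)$, and $\ms L|_B$ with $\ms O(n)|_B$, in such a way that $(\Nm\xi)|_B=(\xi|_B)^2$. The induced norm $V\to\ms O(2n-2)$ satisfies $\Nm(ty)=-q\Nm y$. Locally on $\CP^2$, after trivializing $\ms O(1)$, we can choose a frame of $\ms L$ which has norm $1$ and equals $1$ on $B$. In such a frame,
$$y=y_1+ty_2,\qquad \Nm y=y_1^2-qy_2^2 .$$
There is a unique antilinear lift $\tau$ of $\sigma$ to $\ms L$ which restricts to complex conjugation on $\ms O(n)|_B$. We have $\tau^2=1$ and $\Nm(\tau\xi)=\ol{\Nm\xi}$, because both identities hold up to a constant factor and they hold on $B$.

Our parameter space is
$$\ms A=\{a=(a_1,\dots,a_n)\in(\mathbb R^3)^n\ :\ |a_i|<1,\ \ a_i\neq\pm a_j\text{ for }i\ne j\}.$$
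Let $\ms A^\circ\subset\ms A$ be the open set where the $2n$ points $\pm a_i$ are distinct and no three of them are collinear. Since we only remove subsets of codimension at least two, $\ms A^\circ$ is connected and dense in $\ms A$. For $a\in\ms A$ put
$$\ell_i=a_i\cdot x,\qquad P_a=\prod_i(\ell_i^2-q),\qquad \Lambda_a=\prod_i\ell_i\big|_B .$$
As $H^1(Q,\ms O(2n-4,2))=0$, the section $\Lambda_a$ extends to a section $\xi_a\in H^0(Q,\ms L)$. We choose the extension by a fixed linear map compatible with $\tau$. Since $\Lambda_a^2=P_a|_B$, the expression
\begin{equation}\label{eq:G}
G_a(y)=\frac{P_a-\Nm(\xi_a+ty)}{q},\qquad y\in V,
\end{equation}
is holomorphic. It is quadratic in $y$, with leading part $\Nm y$. We define $X_a$ as the closure of $\{G_a=0\}$ in the $\CP^2$-bundle $\mathbb P(V\oplus\ms O)\supset V$. After a local translation of $y$, its equation is \eqref{eq:D}. The map $\xi\mapsto\tau\xi$, where $\xi=\xi_a+ty$, defines a real structure on $X_a$. Let $f:X_a\to\CP^2$ be the projection, $H=f^*\ms O(1)$, and $E\subset X_a$ the divisor at infinity. Allowing complex $a_i$ near real ones, we obtain a holomorphic family with a real structure.

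Permuting the $a_i$ does not change $X_a$. Changing the sign of one $a_i$ gives an isomorphic space, through $\xi\mapsto-\xi$. A rotation $g\in SO(3)$ acts on $Q$ by $(gx,t)$, preserving the rulings. Its lift to $\ms L$ which is the natural one on $B$ respects $\Nm$ and $\tau$, and gives $X_a\simeq X_{ga}$. All these isomorphisms are real.

\begin{proposition}\label{prop:X}
(i) The discriminant curve of $f$ is the sum of the conics $\Gamma_i=\{\ell_i^2=q\}$. They are distinct and non-singular, and have no real point.
(ii) The divisor $E$ is identified with $Q$, the threefold $X_a$ is non-singular along $E$, and
$$\ms O(E)|_E\simeq\ms O(5-2n,-1),\qquad K_{X_a}=-2H-E.$$
(iii) If $a\in\ms A^\circ$, then the only singularities of $X_a$ are ordinary double points, one over each point of $\Gamma_i\cap\Gamma_j$, $i\ne j$.
\end{proposition}

\begin{proof}
(i) The discriminant of \eqref{eq:D} is $P_a$, and $q-\ell_i^2$ is positive definite.

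(ii) The equation of $E$ is $\Nm y=0$. We identify $z\in Q$ with the line $\{y(\iota z)=0\}$ in the fibre of $V$. These lines form the bundle $\ms O(2n-5,1)$, whose dual is $\ms O(E)|_E$. As $E$ is a non-singular Cartier divisor, $X_a$ is non-singular along it. The canonical class follows by adjunction, since $\det V=\ms O(2n-3)$.

(iii) The points of $\Gamma_i\cap\Gamma_j$ lie on the two distinct real lines $\ell_i=\pm\ell_j$, and each line carries a conjugate pair of them. So there are four points, and the conics meet transversally. A non-real point lies on only one real line. Hence a point common to three of the conics, or to two of them and $B$, would force three of the points $\pm a_i$ to be collinear. A conic bundle is non-singular over the non-singular points of its discriminant. Off $B$, the local equation of $X_a$ is $w_1w_2=P_a$. This proves (iii).
\end{proof}

By (ii) and \cite{FN}, we can contract $E$ along $\rho$, simultaneously for all parameters near a given one. Let $Y_a$ be the resulting space and $C\subset Y_a$ the image of $E$. Then $C$ is a real non-singular rational curve, and $Y_a$ is non-singular along $C$. For $x\in\RP^2$, let $R_x\subset Y_a$ be the image of the non-singular conic $f^{-1}(x)$.

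\begin{lemma}\label{lem:R}
The curves $R_x$, $x\in\RP^2$, are real, non-singular and mutually disjoint. They lie in the non-singular locus of $Y_a$, their normal bundle is $\ms O(1)^{\oplus2}$, and their union contains $C$.
\end{lemma}

\begin{proof}
The conic $f^{-1}(x)$ meets $E$ transversally at two conjugate points $z$ and $\iota z$, which have distinct images in $C$. So $R_x$ is non-singular. The map $p$ sends each fibre of $\rho$ isomorphically onto a tangent line of $B$, and such a line has exactly one real point. Hence each point of $C$ lies on exactly one $R_x$.

The normal bundle of $f^{-1}(x)$ is $T_x\CP^2\otimes\ms O$. That of $R_x$ is obtained by allowing simple poles at $z$ and $\iota z$ in the directions of the fibres of $\rho$. These are the directions of the two tangent lines from $x$ to $B$. They are distinct, so the bundle is $\ms O(1)^{\oplus 2}$.
\end{proof}

\section{Analysis of the fundamental map on the twistor spaces}\label{s:Z}

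We use the following known facts on a twistor space $Z$ of a self-dual structure on $M=n\CP^2$.
\begin{itemize}
\item[(a)] $H^1(\ms O_Z)=0$, and $H^2(Z,\mathbb Z)$ is free of rank $n+1$. A non-zero effective divisor has positive degree. The class of a real divisor is a rational multiple of $F$. (See \cite{Hi81}.)
\item[(b)] An effective divisor of degree one contains at most one twistor line \cite{P92}.
\item[(c)] A real irreducible $S\in|F|$ is a non-singular rational surface, with $K_S=-F|_S$ and $K_S^2=8-2n$. The twistor lines on $S$ are exactly the real members of a real pencil $|R|$ with $R^2=0$ \cite{PP94}.
\item[(d)] Suppose that an open subset of such an $S$ is mapped diffeomorphically onto an open subset of $M$. Then the conformal class there contains a scalar-flat K\"ahler metric for the complex structure of $S$ \cite{Pon92}. (The statement is local: a real section of $F$ is a twistor 2-form, and it becomes parallel when the metric is rescaled to give it constant length.)
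\item[(e)] Small real deformations of $Z$ are twistor spaces \cite{Ko63,AHS,DF89}.
\end{itemize}

We say that $Z$ is of {\em Campana--Kreussler type} if $\dim|F|\ge1$ and $Z$ contains a real non-singular rational curve $C$ with $F\cdot C=6-2n$. The spaces of \cite{CK98} have this property. Conversely, we shall see that it implies that $\dim|F|=2$ and that $Z$ is Moishezon. So it is the usual notion (see \cite[Theorem 3.7]{Kr99} and, for $n=4$, \cite[Section 5.2]{Hon10}). In the rest of this section $Z$ is of this type, $\mu:\tilde Z\to Z$ is the blowup at $C$, and $E$ is the exceptional divisor.

\subsection{The conic bundle and its discriminant}\label{ss:map}

\begin{proposition}\label{prop:F}
(i) All members of $|F|$ are irreducible, $\dim|F|=2$, and $\Bs\,|F|=C$.
(ii) The class $H=\mu^*F-E$ defines a flat morphism $f:\tilde Z\to\CP^2$. Its fibres over $\RP^2$ are the strict transforms of twistor lines.
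(iii) The map $f|_E$ can be identified with $p:Q\to\CP^2$, compatibly with $\sigma$ and so that $\mu|_E=\rho$. We then have $\ms O(E)|_E\simeq\ms O(5-2n,-1)$.
\end{proposition}

\begin{proof}
Since $F\cdot C<0$, every member of $|F|$ contains $C$. If $D$ is an effective divisor of degree one, then $D+\ol D\in|F|$, so $C\subset D$. Every twistor line which meets $C$ then meets $D$ in two points, and so lies in $D$. This contradicts (b), as $C$ is not a twistor line. So all members of $|F|$ are irreducible.

Let $S$ be any real member. On $S$ we have $C^2=4-2n$. Since $\dim|F|\ge1$, the class $R'=-K_S-C$ is effective, and
$$R'^2=0,\qquad K_S\cdot R'=-2,\qquad R'\cdot R=2-C\cdot R .$$
The real curve $C$ is not contained in a member of $|R|$, and $C\cdot R$ is even because $\sigma$ has no fixed point. Hence $C\cdot R=2$, and $R'$ is supported on members of $|R|$. It follows that $R'\sim R$, so that
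\begin{equation}\label{eq:K}
|{-K_S}|=C+|R| .
\end{equation}
As $H^1(\ms O_Z)=0$, we obtain $\dim|F|=2$, and the base scheme of $|F|$ is $C$. Thus $f$ is a morphism. For a real line $l\subset\CP^2$, the surface $S_l=f^{-1}(l)$ is isomorphic to a real member of $|F|$. On it, $f$ is the map given by $|R|$, and $E$ cuts out $C$. Every point of $\CP^2$ lies on a real line. So we obtain (ii), and we see that $f|_E$ is finite of degree two.

On the ruled surface $E$, the class $H$ is ample, has degree one on the fibres, and has square two. Hence $E\simeq\CP^1\times\CP^1$ and $H|_E=\ms O(1,1)$. The branch curve is a non-singular real conic. It has no real point since $E$ has none. So we may take it to be $B$, and we arrange $\mu|_E=\rho$ by the choice of the sign of $t$. Finally $\ms O(E)|_E=(\mu^*F-H)|_E=\ms O(6-2n,0)\otimes\ms O(-1,-1)$.
\end{proof}

By \eqref{eq:K}, the class $-K_{S_l}$ is nef on the fibres of $S_l\to l$, and it agrees there with $E$. Contracting the $(-2)$-curves in these fibres gives a conic bundle, embedded fibrewise by its anticanonical class. Hence for each fibre $\Phi$ of $f$, we have $h^1(\ms O_\Phi)=0$, and $\ms O(E)|_\Phi$ is globally generated with $h^0=3$ and $h^1=0$. Therefore $f_*\ms O(E)$ is a vector bundle of rank three, fitting into an exact sequence
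\begin{equation}\label{eq:ext}
0\lra\ms O\lra f_*\ms O(E)\lra p_*\ms O(5-2n,-1)\lra0 .
\end{equation}
It defines a real birational morphism from $\tilde Z$ onto a conic bundle $X$ in a $\CP^2$-bundle over $\CP^2$. This morphism contracts exactly the components of fibres which are disjoint from $E$. In particular $Z$ is Moishezon. Since $R^1f_*\ms O=0$, we also have $H^i(\ms O_{\tilde Z})=0$ for $i>0$, so that ${\rm Pic}\,\tilde Z$ has rank $n+2$.

\begin{proposition}\label{prop:disc}
The morphism $\tilde Z\to X$ contracts no divisor. The discriminant curve of $X$ is $\{P_a=0\}$ for some $a\in\ms A$. Each $f^{-1}(\Gamma_i)$ consists of two divisors, which are exchanged by $\sigma$.
\end{proposition}

\begin{proof}
A contracted divisor lies over a curve. It is disjoint from $E$, because its general fibre is and $f|_E$ is finite. So the sum of all contracted divisors is a real divisor on $Z$ disjoint from $C$. By (a) and $F\cdot C\neq0$, it is zero. Hence for a general real line $l$, each singular fibre of $S_l$ consists of two $(-1)$-curves. There are $2n$ such fibres, since $K_{S_l}^2=8-2n$. So the discriminant curve is reduced of degree $2n$.

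A line bundle of degree zero on the general fibre of $f$ is equivalent to a combination of divisors lying over curves. Hence $({\rm Pic}\,\tilde Z)\otimes\mathbb Q$ is generated by $H$, $E$, and one divisor for each irreducible curve $\Gamma\subset\CP^2$ whose inverse image is reducible. So there are at least $n$ such curves, all contained in the discriminant. None is a line, by Proposition \ref{prop:F} (i). Therefore the discriminant consists of exactly $n$ irreducible conics $\Gamma_1,\dots,\Gamma_n$, and each $f^{-1}(\Gamma_i)$ is a sum $D+D'$ of two divisors.

Let $e\subset D$ and $e'\subset D'$ be the components of a general fibre over $\Gamma_i$. The classes $H$ and $E$ have degree zero on $e-e'$. By (a), so has every real divisor. Since $D\cdot(e-e')=-2$, we get $\ol D\cdot(e-e')=2$, and this forces $\ol D=D'$.

As $E\cdot e=1$, the curve $D\cap E$ maps with degree one onto $\Gamma_i$. It is therefore a plane section of $Q$ of the form $t=\ell_i(x)$, with $\ell_i$ linear. Thus $\Gamma_i=\{\ell_i^2=q\}$, and $D'\cap E$ is the curve $t=-\ell_i$. The conjugate of $t=\ell_i$ is $t=-\ol\ell_i$. Hence $\ell_i=a_i\cdot x$ with $a_i$ real. The fibres over $\RP^2$ are non-singular, so $\Gamma_i$ has no real point, which means $|a_i|<1$. The conics are distinct, so $a_i\ne\pm a_j$.
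\end{proof}

We call the subset $\{\pm a_1,\dots,\pm a_n\}$ of $\ms H^3/\{\pm1\}$ the {\em configuration} of $Z$. It is well defined up to the real projective transformations preserving $B$, that is, up to $SO(3)$.

\subsection{Defining equation of the conic bundle}

\begin{theorem}\label{thm:form}
Let $Z$ be a twistor space of Campana--Kreussler type with configuration $a$. Then there is a real isomorphism $X\simeq X_a$ over $\CP^2$ which is the identity on $E=Q$. Thus $\tilde Z$ is a real small resolution of $X_a$.
\end{theorem}

\begin{proof}
By \eqref{eq:ext}, $X\setminus E$ lies in an affine bundle modelled on the dual of $p_*\ms O(5-2n,-1)$. By duality for the double covering $p$, this dual is $V$, and $E$ is the zero locus of the norm. So $X\setminus E$ has a unique equation $G=0$, with values in $\ms O(2n-2)$, whose leading part is $\Nm y$. Locally we write
$$G=y_1^2-qy_2^2+2b_1y_1+2b_2y_2+c .$$
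Off $B$, the centre of this conic is $y_0=-b_1+tb_2/q$. Hence
$$\xi:=t(y-y_0)=(qy_2-b_2)+t(y_1+b_1)$$
is a globally defined holomorphic map from the affine bundle to $p_*\ms L$. The restriction $\Lambda:=\xi|_B=-b_2|_B$ does not depend on $y$. The map $\xi$ identifies local sections of the affine bundle with local sections of $\ms L$ which restrict to $\Lambda$ on $B$. A direct computation gives
\begin{equation}\label{eq:P}
\Nm\xi=P-qG,\qquad P:=b_2^2-qb_1^2+qc ,
\end{equation}
and $P\in H^0(\ms O(2n))$ is the discriminant of $G$.

By Proposition \ref{prop:disc}, $P$ is a non-zero multiple of $P_a$. Multiplying $\xi$ by a constant, we may assume $P=P_a$. Then \eqref{eq:P} gives $\Lambda^2=\Lambda_a^2$, and after a change of the sign of $\xi$ we have $\Lambda=\Lambda_a$. Comparing \eqref{eq:P} with \eqref{eq:G}, we obtain $X\simeq X_a$.

It remains to compare the real structures. That of $X$ acts on the affine bundle and preserves the centres. So it acts on $\xi$ by an antilinear lift of $\sigma$ to $\ms L$, that is, by $\kappa\tau$ for a constant $\kappa$. It preserves the equation $\Nm\xi=P_a$, so $\kappa=\pm1$. If $\Lambda_a\ne0$, then $\kappa=1$ because $\Lambda_a$ is preserved.

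If $\Lambda_a=0$, then one of the points, say $a_n$, is the origin, and $\Gamma_n=B$. In this case $\xi=ty$, and the two divisors over $B$ are $y|_B=\pm\prod_{i<n}\ell_i$. Since $\sigma$ sends $t$ to $-\ol t$, these divisors are exchanged by $\tau$ and preserved by $-\tau$. So $\kappa=1$ by Proposition \ref{prop:disc}.
\end{proof}

The definition of $P$ in this proof is local on $\CP^2$. It depends only on the conic bundle, on the identification of $E$ with $Q$, and on the identification of $\ms O(E)|_E$ with $\ms O(5-2n,-1)$. Changing the last identification by a constant multiplies $P$ by a constant. We shall use this observation below.

\section{Existence of the twistor spaces}\label{s:exist}

Let $\ms T\subset\ms A$ be the set of those $a$ which are the configuration of some twistor space of Campana--Kreussler type on $n\CP^2$. We are going to prove $\ms T=\ms A$.

\subsection{An estimate for scalar-flat K\"ahler metrics}

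\begin{lemma}\label{lem:est}
Let $(S,\omega)$ be a scalar-flat K\"ahler surface, $\Omega$ a nowhere vanishing holomorphic 2-form on $S$, and $u:S\to\mathbb C^k$ a holomorphic map. Put $h=\log\big(\omega^2/(\Omega\wedge\ol\Omega)\big)$. Let $K\subset S$ be compact, and suppose that
$$|u|,\quad|h|,\quad|\partial u|_\omega,\quad|\partial h|_\omega$$
are at most $A$ on $\partial K$. Then they are bounded on $K$ by a constant depending only on $A$.
\end{lemma}

\begin{proof}
We may assume that $S$ is connected and $K\neq S$, which is the only case we shall use (the other case being excluded by our convention that $\partial K$ is non-empty). We use the Laplacian $\Delta=\sum\nabla_j\nabla_{\bar j}$ in a unitary frame, and subscripts denote covariant derivatives. The Ricci tensor is $R_{i\bar j}=-h_{i\bar j}$, so $\Delta h=0$. Also $\Delta|u|^2=|\partial u|^2$. By the maximum principle, $|h|\le A$ and $|u|\le A$ on $K$.

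The Bochner formula for $h$ reads
$$\Delta|\partial h|^2=\sum|h_{ij}|^2+\sum|h_{i\bar j}|^2-\sum h_{i\bar j}h_{\bar i}h_j .$$
Further we have $\Delta e^{h/2}=\frac14e^{h/2}|\partial h|^2$. In $\Delta(e^{h/2}|\partial h|^2)$, the cross term of the product rule is
$$e^{h/2}\Big({\rm Re}\sum h_{ij}h_{\bar i}h_{\bar j}+\sum h_{i\bar j}h_{\bar i}h_j\Big).$$
Its second summand cancels the last term of the Bochner formula, and we obtain
\begin{equation}\label{eq:CC}
\Delta\big(e^{h/2}|\partial h|^2\big)
=e^{h/2}\Big(\sum\big|h_{ij}+\tfrac12h_ih_j\big|^2+|\Ric|^2\Big)\ge e^{h/2}|\Ric|^2 .
\end{equation}
Next, since $u$ is holomorphic,
$$\Delta|\partial u|^2\ge|\nabla\partial u|^2-|\Ric|\,|\partial u|^2,\qquad
\big|\partial|\partial u|^2\big|^2\le|\partial u|^2\,|\nabla\partial u|^2 .$$
Hence
\begin{equation}\label{eq:Lu}
\Delta\log(1+|\partial u|^2)\ge-|\Ric| .
\end{equation}
Consider the function
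$$\Psi=\log(1+|\partial u|^2)+e^{h/2}|\partial h|^2+e^h+|u|^2 .$$
Adding \eqref{eq:CC} and \eqref{eq:Lu}, and using $\Delta e^h=e^h|\partial h|^2$, we get
\begin{align*}
\Delta\Psi&\ge e^{h/2}|\Ric|^2-|\Ric|+e^h|\partial h|^2+|\partial u|^2\\
&\ge e^h|\partial h|^2+|\partial u|^2-\tfrac14e^{-h/2}.
\end{align*}
Let $\Psi|_K$ attain its maximum at a point $z$. If $z\in\partial K$, then $\Psi(z)$ is bounded by the hypothesis. Otherwise $\Delta\Psi(z)\le0$. Then $|\partial h|$ and $|\partial u|$ are bounded at $z$ in terms of $A$, and so is $\Psi(z)$. All four terms of $\Psi$ are non-negative, so the lemma follows.
\end{proof}

\subsection{Limits of the twistor spaces}

\begin{proposition}\label{prop:closed}
Let $a^\nu\in\ms T$ converge to $a\in\ms A$, and let $M_\nu$ be a self-dual manifold whose twistor space $Z_\nu$ has configuration $a^\nu$. Then, after passing to a subsequence and applying diffeomorphisms, the conformal structures converge smoothly to a self-dual structure on $n\CP^2$. Its twistor space is of Campana--Kreussler type and has configuration $a$. In particular, $\ms T$ is closed in $\ms A$.
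\end{proposition}

\begin{proof}
By Theorem \ref{thm:form}, there are real morphisms $Z_\nu\to Y_{a^\nu}$ which are isomorphisms over the non-singular locus. Below, $b$ denotes a point of $\ms A$ close to $a$, and $\nu$ is large.

\smallskip
{\em Step 1. A neighborhood of $\RP^2$.}
For $b=a^\nu$, the curves $R_x\subset Y_b$ are twistor lines by Proposition \ref{prop:F}. In particular they have no real point. For a non-singular real conic, having a real point is an open condition. So the curves $R_x\subset Y_a$ have no real point either.

We now apply Kodaira's stability theorem \cite{Ko63} and the inverse twistor construction \cite{AHS} to the compact family of disjoint curves in Lemma \ref{lem:R}. We obtain a connected 4-manifold $U$ containing $\RP^2$, open sets $W_b$ in the non-singular locus of $Y_b$, and fibrations
$$\pi_b:W_b\lra U,\qquad \pi_b^{-1}(x)=R_x\ \text{ for }x\in\RP^2 .$$
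They depend smoothly on $b$, and they make $W_b$ the twistor space of a self-dual structure on $U$. Note that $C\subset W_b$. For $b=a^\nu$, the fibres of $\pi_b$ are real deformations of twistor lines of $Z_\nu$, and hence they are twistor lines. Thus $U$ is an open subset of every $M_\nu$, and the conformal structures converge on $U$.

\smallskip
{\em Step 2. The complement of $\RP^2$.}
Choose a real line $l\subset\CP^2$ which misses the singular points of $\{P_a=0\}$. It meets each $\Gamma_i$ in a conjugate pair of points, so it is transversal to the discriminant. Let $S_b\subset Y_b$ be the image of $f^{-1}(l)$. These are non-singular surfaces in the non-singular locus of $Y_b$, and they form a smooth family.

Take an affine coordinate $z$ on $l$ for which the real circle is $|z|=1$, and trivialize $V$ and $\ms O(1)$ over the $z$-plane. Let $S_b^+$ be the part of $S_b\setminus C$ over the disc $|z|<1$. It is the non-singular hypersurface
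$$S_b^+=\{(z,y_1,y_2)\in\mathbb C^3\ :\ |z|<1,\ G_b(z,y_1,y_2)=0\}.$$
The Poincar\'e residue $\Omega_b$ of $dz\wedge dy_1\wedge dy_2/G_b$ is a nowhere vanishing holomorphic 2-form on $S_b^+$.

Let $b=a$ or $b=a^\nu$. After shrinking $U$, the only fibres of $\pi_b$ contained in $S_b$ are the $R_x$ with $x\in l$. For $b=a^\nu$ this is (c). For $b=a$ it holds because a curve on $S_a$ close to a fibre of $S_a\to l$ is itself a fibre. A fibre of $\pi_b$ over $U\setminus\RP^2$ misses all the $R_x$, and hence misses $C$. It has intersection number two with $S_b$. So it meets $S_b$ transversally in two conjugate points, exactly one of which lies in $S_b^+$. Therefore
\begin{equation}\label{eq:glue}
\pi_b:S_b^+\cap W_b\lra U\setminus\RP^2
\end{equation}
is a diffeomorphism.

For $b=a^\nu$, the same argument applies to all twistor lines, and identifies $S_b^+$ with $M_\nu\setminus\RP^2$. By (d), the conformal class contains a scalar-flat K\"ahler metric $\omega_\nu$ on this surface. It is unique up to a constant factor, which we normalize at one point of $U\setminus\RP^2$.

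On compact subsets of the connected manifold $U\setminus\RP^2$, both the conformal structures and the complex structures converge smoothly. Choose convergent metrics in the conformal classes. The differential of the logarithm of the conformal factor leading to $\omega_\nu$ is given by the Lee form of the chosen metric, so it converges. Hence $\omega_\nu$ converges smoothly to a K\"ahler metric on compact subsets of $U\setminus\RP^2$.

\smallskip
{\em Step 3. Uniform bounds.}
Fix a tubular neighborhood $U'$ of $\RP^2$ with compact closure in $U$, and put $K_b=S_b^+\setminus\pi_b^{-1}(U')$. The open set $\pi_b^{-1}(U')$ contains $C$ and the fibres of $S_b$ over $|z|=1$. So $K_b$ is compact, and the sets $K_b$ stay in a compact subset of the total space of the family $\{S_b^+\}$. The boundary $\partial K_b$ lies over $\partial U'$.

Apply Lemma \ref{lem:est} to $\omega_\nu$, with $\Omega=\Omega_{a^\nu}$, $u=(z,y_1,y_2)$ and $K=K_{a^\nu}$. By Step 2, the constant $A$ is independent of $\nu$. Let $\omega_0$ be the metric induced from $\mathbb C^3$, and $h_\nu$ the function $h$ of the lemma. The bound on $|\partial u|$ bounds $\omega_0$ by a multiple of $\omega_\nu$. The bound on $h_\nu$ bounds $\omega_\nu^2$ by a multiple of $\omega_0^2$. Hence there is a constant $A'$, independent of $\nu$, such that
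$$A'^{-1}\omega_0\le\omega_\nu\le A'\omega_0,\qquad |h_\nu|+|dh_\nu|_{\omega_0}\le A'\qquad\text{on }K_{a^\nu}.$$
By Step 2, similar bounds hold on any compact subset of the family $\{S_b^+\}$.

In a small coordinate ball we can therefore write $\omega_\nu=i\partial\ol\partial\phi_\nu$, with $\phi_\nu$ and its Laplacian uniformly bounded. The function $\log\det\big((\phi_\nu)_{i\bar j}\big)$ differs from $h_\nu$ by a smoothly convergent function, so it is uniformly Lipschitz. The interior estimate for the complex Monge--Amp\`ere equation with bounded Laplacian and positive H\"older continuous right-hand side \cite{W12} bounds $\phi_\nu$ in $C^{2,\alpha}$. We then apply the Schauder estimates alternately to $\Delta_{\omega_\nu}h_\nu=0$ and to the Monge--Amp\`ere equation, and obtain bounds on all derivatives. So a subsequence of $\omega_\nu$ converges smoothly on compact sets to a scalar-flat K\"ahler metric $\omega$ on $S_a^+$.

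\smallskip
{\em Step 4. The limit.}
Glue $S_a^+$ and $U$ by the map \eqref{eq:glue}. The result is a compact manifold $M$, the union of $K_a$ and the closure of $U'$ along their common boundary. The class of $\omega$ agrees with the conformal structure of $U$ on the overlap, so $M$ is self-dual. The manifold $M_\nu$ is obtained by the same gluing from data which converge smoothly. Hence $M$ is diffeomorphic to $M_\nu=n\CP^2$, and the conformal structures converge under suitable diffeomorphisms.

Let $Z$ be the twistor space of $M$. By upper semicontinuity, $\dim|F|\ge2$. Moreover $Z$ contains $W_a$, and so it contains the real curve $C$, for which $F\cdot C=6-2n$. Thus $Z$ is of Campana--Kreussler type.

It remains to find its configuration $a'$. The spaces $\tilde Z$ and $X_a$ share a neighborhood of the union of $E$ and the fibres over $\RP^2$. These fibres have trivial normal bundle, so their deformations are the nearby fibres for both projections to $\CP^2$. Hence the two projections define the same covering involution on $E$, and we may identify $E$ with $Q$ in the same way in both spaces. The two conic bundles then coincide over a neighborhood of $\RP^2$. The two identifications of $\ms O(E)|_E$ with $\ms O(5-2n,-1)$ are defined on the whole of $E$, so they differ by a constant. By the observation following Theorem \ref{thm:form}, $P_{a'}$ is a constant multiple of $P_a$. So $a'$ and $a$ are the same configuration.
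\end{proof}

\subsection{Completion of the existence proof}

\begin{proposition}\label{prop:open}
The set $\ms T\cap\ms A^\circ$ is open and non-empty. It contains configurations of twistor spaces arbitrarily close to a LeBrun twistor space.
\end{proposition}

\begin{proof}
Let $a\in\ms T\cap\ms A^\circ$ be the configuration of $Z$. By Proposition \ref{prop:X} (iii), the singular points of $X_b$, for complex $b$ near $a$, form a locally trivial family of ordinary double points. So the small resolution $\tilde Z\to X_a$ extends uniquely to a simultaneous one, and the real structure lifts to it. Contracting $E$ along $\rho$, we obtain a holomorphic deformation $\{Z_b\}$ of $Z$ with a real structure.

By (e), $Z_b$ is a twistor space for real $b$ near $a$. From $K_{X_b}=-2H-E$ we see that $F$ pulls back to $H+E$. Hence $\dim|F|\ge2$ and $F\cdot C=6-2n$. So $Z_b$ is of Campana--Kreussler type, and its configuration is $b$. This proves openness.

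For the rest we follow the deformation argument of \cite{Kr97,CK98}. Let $Z_0$ be a LeBrun twistor space and $S_0$ a general real member of $|F|$. Then $S_0$ is the blowup of $\CP^1\times\CP^1$ at $n$ points of a $(0,1)$-curve and at their conjugates, and the twistor lines on it are the real $(1,0)$-curves. Since $Z_0$ is Moishezon, we have $H^2(\Theta_{Z_0}(-S_0))=0$ \cite{C91}. By Horikawa's co-stability theorem \cite{Hor76} and (e), every small real deformation of $S_0$ is then a member of $|F|$ on a twistor space close to $Z_0$ (compare \cite[Section 5]{Hon10}).

The two $(0,1)$-curves and a real $(1,0)$-curve form a real $(1,2)$-curve. Deform it to a non-singular real $(1,2)$-curve $C_0$, and move the $2n$ points with it, keeping them in conjugate pairs. Let $S$ be the blowup at the new points, and $Z$ a twistor space containing it. The strict transform $C$ of $C_0$ satisfies $F\cdot C=6-2n$ and \eqref{eq:K}. So $Z$ is of Campana--Kreussler type.

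We claim that its configuration $a$ lies in $\ms A^\circ$ if the points are general on $C_0$. Let $l$ be the real line with $S=S_l$, and let $a_i'$ be the orthogonal projection of $a_i$ to the corresponding plane in $\mathbb R^3$. The form $q|_l$ is determined, up to a factor, by the branch points of $C_0\to l$. The singular fibres of $S$ lie over the zeros of the forms $(a_i'\cdot x)^2-q|_l$. If $a\notin\ms A^\circ$, then three of the points $\pm a_i'$ are collinear or two of them coincide. The positions of the singular fibres which arise from such $(a_1',\dots,a_n')$ form a set of measure zero, being the image of a null set under a smooth map between manifolds of dimension $2n$. On the other hand, as the points move on $C_0$, these positions fill an open set. This proves the claim.
\end{proof}

\begin{theorem}\label{thm:exist}
Let $n\ge4$. For any $n$ distinct points $\pm a_1,\dots,\pm a_n$ of $\ms H^3/\{\pm1\}$, there is a self-dual conformal structure on $n\CP^2$ whose twistor space is a small resolution of $Y_a$. This twistor space is of Campana--Kreussler type, and its configuration is the given one.
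\end{theorem}

\begin{proof}
By Propositions \ref{prop:closed} and \ref{prop:open}, the set $\ms T\cap\ms A^\circ$ is non-empty, open and closed in the connected set $\ms A^\circ$. So $\ms A^\circ\subset\ms T$. Since $\ms A^\circ$ is dense in $\ms A$, Proposition \ref{prop:closed} gives $\ms T=\ms A$. The description of the twistor space follows from Theorem \ref{thm:form}.
\end{proof}

\section{Moduli space of the twistor spaces}\label{s:moduli}

A priori, different small resolutions of $Y_a$ might be twistor spaces of different conformal structures. The next proposition shows that this does not happen.

\begin{proposition}\label{prop:unique}
Let $M$ and $M'$ be self-dual manifolds whose twistor spaces are of Campana--Kreussler type, with configurations $a$ and $a'$. Then conformal diffeomorphisms $M\to M'$ correspond bijectively to those real isomorphisms $X_a\to X_{a'}$ which preserve $E$ and cover an element of $SO(3)$, acting on $\CP^2$ and on $Q$.
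\end{proposition}

\begin{proof}
A conformal diffeomorphism preserves orientation, because the signature is non-zero. So it lifts to a real isomorphism of the twistor spaces, which preserves $|F|$ and $C$. The induced isomorphism $X_a\to X_{a'}$ covers a real projective transformation preserving $B$, and it preserves the ruling $\rho$. So it is of the stated kind, and it clearly determines the diffeomorphism.

Conversely, take an isomorphism of this kind. It gives a real isomorphism between neighborhoods of $\bigcup_xR_x$ in the two twistor spaces. Hence it gives a conformal diffeomorphism between neighborhoods of $\RP^2$ in $M$ and $M'$.

Choose a real line $l$ as in Step 2 of the proof of Proposition \ref{prop:closed}, and use its image for $a'$. We obtain a biholomorphism $S_a^+\to S_{a'}^+$, that is, a diffeomorphism $M\setminus\RP^2\to M'\setminus\RP^2$. It agrees with the previous map near $\RP^2$. Under it, the two scalar-flat K\"ahler metrics are conformal near $\RP^2$, and hence proportional there. Scalar-flat K\"ahler metrics are real analytic in holomorphic coordinates, and $S_a^+$ is connected. So the metrics are proportional everywhere, and the two maps glue to a conformal diffeomorphism $M\to M'$.
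\end{proof}

\begin{theorem}\label{thm:moduli}
Let $n\ge4$. Taking the configuration defines a bijection
$$
\left\{\begin{array}{c}\text{self-dual structures on }n\CP^2\\ \text{of Campana--Kreussler type}\end{array}\right\}\Big/{\rm Diff}
\ \ \lra\ \
\left\{\begin{array}{c}\text{sets of $n$ distinct}\\ \text{points of }\ms H^3/\{\pm1\}\end{array}\right\}\Big/SO(3).
$$
Its inverse is continuous for the $C^\infty$ topology. In particular, the moduli space is connected.

The conformal automorphism group of such a structure maps onto the stabilizer of the configuration in $SO(3)$. The kernel has order two if the origin belongs to the configuration, and is trivial otherwise.
\end{theorem}

\begin{proof}
The map is surjective by Theorem \ref{thm:exist}. It is injective by Proposition \ref{prop:unique} and the isomorphisms listed before Proposition \ref{prop:X}. By Proposition \ref{prop:closed} and injectivity, any convergent sequence of configurations has a subsequence along which the structures converge to that of the limit. So the inverse is continuous. The moduli space is connected because $\ms A$ is.

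The same isomorphisms and Proposition \ref{prop:unique} show that the automorphism group maps onto the stabilizer. An element of the kernel is the identity on $E$, and acts on $\ms O(E)|_E$ by a constant. By the proof of Theorem \ref{thm:form}, it acts by $\xi\mapsto\kappa\xi$ for a constant $\kappa$. This map preserves $X_a$ if and only if $\kappa^2=1$ and $\kappa\Lambda_a=\Lambda_a$. Finally, $\Lambda_a=0$ if and only if one of the $a_i$ is zero.
\end{proof}

A general configuration has trivial stabilizer. So the family has dimension $3n-3$, and its general member has no conformal symmetry. Combining the theorem with \cite[Theorems 3.6 and 3.7]{Kr99} and Proposition \ref{prop:open}, we obtain the following.

\begin{corollary}
Let $n\ge5$. The self-dual structures on $n\CP^2$ whose twistor spaces satisfy $\dim|F|\ge2$ are precisely
\begin{itemize}
\item[(A)] LeBrun's structures, given by arbitrary sets of $n$ distinct points of $\ms H^3$ and the equation \eqref{eq:A}, and
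\item[(D)] the structures of Theorem \ref{thm:exist}, given by arbitrary sets of $n$ distinct points of $\ms H^3/\{\pm1\}$ and the equation \eqref{eq:D}.
\end{itemize}
Every structure of the second kind lies in the same connected component of the moduli space of self-dual structures as those of the first kind.
\end{corollary}

\end{document}
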